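# An effective Yau theorem and a uniform algorithm for Kähler–Einstein metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Ricci-flat or negative Kähler–Einstein metric of a smooth projective variety is controlled, with all its derivatives, by a power of the condition number $\kappa$ of the defining equations. Its potential is $O(\log\kappa)$. The estimates hold on the whole parameter space, with no hypothesis on nearby singular varieties, and they persist along a regularized continuity path. Following this path gives a deterministic algorithm that computes the metric without an initial guess, in time polynomial in $\kappa$ and in the number of digits. For complete intersections of general type the time is also polynomial in the degree.

## 1. Introduction

The theorems of Yau [24] and Aubin [1] provide a Kähler–Einstein metric on every projective manifold whose first Chern class is zero or negative. These metrics are rarely known in closed form. They have been approximated on lattices [12], by balanced metrics [7, 9], by energy minimization [11] and by neural networks [17]. On a fixed manifold, balanced metrics converge as their degree grows [3, 14], and a computer-assisted construction of one Calabi–Yau metric was recently given in [8].

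This leaves open how the cost of the problem depends on the variety. The usual measure of difficulty in numerical algebraic geometry is a condition number $\kappa$, which blows up at singular varieties [5]. One would like a single algorithm that works for all inputs and is polynomial in $\kappa$. The obstacle is analytic. In Yau's second order estimate the curvature of the reference metric appears in an exponent, which gives bounds of the form $\exp(\kappa^C)$.

Sharper estimates are known for particular degenerations, building on Kołodziej's work [16]. Di Nezza, Guedj and Guenancia [6] bound the potentials in families with mildly singular limits. Li [18] obtains a logarithmic bound along a one-parameter polarized Calabi–Yau degeneration, with constants that depend on the degeneration.

We prove bounds that depend on $\kappa$ alone. If $X\subset\mathbb P^N$ is cut out by equations of degree at most $d$ and $\omega$ is the Fubini–Study form, then

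$$\omega_{KE}=\omega+dd^c\varphi,\qquad \operatorname{osc}\varphi\le C\log\kappa,\qquad \kappa^{-C}\omega\le\omega_{KE}\le\kappa^{C}\omega,$$

with $C=C(N,d)$, and higher derivatives obey similar bounds (Theorem 3.1). The main new ingredient is an integrability estimate for quasi-plurisubharmonic functions that is polynomial in $\kappa$ (Theorem 2.7). We deduce that $\omega_{KE}$ can be computed to relative error $\varepsilon$ in time polynomial in $\kappa$ and $\log(1/\varepsilon)$ (Theorem 4.2). To our knowledge, no earlier algorithm has such a guarantee uniformly in the variety. In outline, the method is the following.

- Add a term $\beta\varphi$ to the Monge–Ampère equation, with $\beta$ large enough to dominate the negative Ricci curvature of $\omega$.
- Decrease $\beta$ while switching on the Ricci potential, so that a lower Ricci bound is preserved.
- After each change of parameter take one Newton step, realized as a linear program. The changes are small enough that the iterate stays in the region of convergence.

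Using a path with a lower Ricci bound in order to apply the Chern–Lu inequality is an idea of the Ricci continuity method of Jeffres, Mazzeo and Rubinstein [13]. Warm starts along a decreasing regularization parameter are used for Tikhonov functionals in [21, 23].

Section 2 fixes the assumptions and states the integrability estimate. Section 3 contains the a priori estimates and the analysis of one Newton step, and Section 4 assembles the algorithm. Section 5 gives examples. The longer proofs are in Section 6, and a list of constants closes the paper.

## 2. Preliminaries

We write $dd^c=i\partial\bar\partial$, $\omega=dd^c\log|z|^2$, $\omega_\varphi=\omega+dd^c\varphi$ and $\operatorname{Ric}\omega=-dd^c\log\omega^n$. Let $X\subset\mathbb P^N$ be the zero set of $f=(f_1,\dots,f_r)$, where the $f_i$ are linearly independent homogeneous polynomials of degree at most $d$.

**Assumption 2.1.**

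(i) $X$ is smooth and connected of dimension $n\ge1$, and $Df$ has rank $N-n$ along $X$.

(ii) $c_1(K_X)=m\,c_1(\mathcal O(1))$ in $H^2(X,\mathbb R)$ for some $m\ge0$.

This covers every projective manifold with $c_1=0$ in any embedding, and every manifold with ample canonical bundle in a pluricanonical embedding. By [1, 24] there is a unique metric $\omega_{KE}\in[\omega]$ with $\operatorname{Ric}\omega_{KE}=-m\,\omega_{KE}$.

**Definition 2.2.** Let $\|f\|=\max_{|z|=1}|f(z)|$, and let $\sigma_{N-n}$ denote the $(N-n)$-th singular value. The *condition number* of $f$ is

$$\kappa=\max\Big\{2,\ \max_{|z|=1,\ f(z)=0}\frac{\|f\|}{\sigma_{N-n}(Df(z))}\Big\}.$$

In proofs we normalize $\|f\|=1$. The letter $C$ denotes constants that depend only on $N$ and $d$, and $K$ denotes quantities bounded by $(d\kappa)^C$. Both may grow from line to line.

By the *general type case* we mean $r=N-n$ and $m\ge1$. There Theorem 2.7 is not used, and all other constants $C$ depend on $N$ only.

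**Lemma 2.3.** *There is $\varrho\ge1/K$ with the following property. For $x\in X$, choose unitary coordinates with $x=[1:0:\dots:0]$, and affine coordinates $(w,w')\in\mathbb C^n\times\mathbb C^{N-n}$ with $T_xX=\{w'=0\}$. Then $X\cap\{|w|,|w'|<\varrho\}$ is the graph of a holomorphic map $\Gamma$ over $\{|w|<\varrho\}$, and $\|D\Gamma\|\le1/10$.*

*Proof.* The singular value decomposition gives $N-n$ unit combinations of the $f_i$ whose Jacobian in $w'$ at $x$ has an inverse of norm at most $\kappa$. By Cauchy's estimate their second derivatives are at most $Cd^2$ within distance $1/d$ of $x$. By the implicit function theorem, their zero set is such a graph for some $\varrho\ge1/K$. It is a connected $n$-manifold containing the $n$-dimensional piece of $X$, so the two coincide. ∎

We call $w$ a *standard chart*. In it $\omega$ is uniformly equivalent to the Euclidean metric, and on $|w|\le\varrho/2$ its $j$-th derivatives are at most $K^{j+1}j!$. By Bézout's theorem $D=\deg X\le d^N$. Hence $X$ can be covered by at most $K$ balls of any given radius $1/K$. Chaining such balls gives a Poincaré inequality on $X$ with constant $K$.

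**Definition 2.4.** Put $s=n+7$. We write $u\in\mathcal G(M,R)$ if

$$|\partial^\nu u|\le MR^{|\nu|}(|\nu|!)^s$$

for all $\nu$, on $|w|\le\varrho/2$, in every standard chart.

These Gevrey classes are stable under products, differentiation, changes of standard chart, and inversion of matrices whose inverse is bounded by $K$. In each case the constants change polynomially. We use the seminorms

$$[u]=\inf_{c\in\mathbb R}\|u-c\|_{C^2},\qquad [u]_2=\inf_{c\in\mathbb R}\|u-c\|_{L^2}.$$

The next two lemmas are proved in Section 6.1.

**Lemma 2.5.** *Let $b\ge K$ and $u\in\mathcal G(2^b,b)$, and let $Z\subset X$ be $b^{-C}$-dense with $C$ large enough. Then*

$$[u]\le b^C\big([u]_2+2^{-b}\big),\qquad [u]\le b^C\big(\operatorname{osc}_Zu+2^{-b}\big).$$

Let $\mathcal V_k$ be the set of real functions $p(z,\bar z)/|z|^{2k}$, where $p$ has bidegree $(k,k)$ and the real and imaginary parts of its coefficients are at most $2^{k^2}$ in modulus.

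**Lemma 2.6.** *Let $u\in\mathcal G(K,K)$, $J\ge1$ and $k\ge(KJ)^C$. Then some $u_*\in\mathcal V_k$ satisfies $\|u-u_*\|_{C^2}\le2^{-J}$. Moreover $\mathcal V_k\subset\mathcal G(2^b,b)$ for some $b\le(Kk)^C$.*

The following estimate is the basis of the paper. It needs only Assumption 2.1 (i), and its proof is in Section 6.2.

**Theorem 2.7.** *There is $\alpha=\alpha(N,d)>0$ such that every smooth $\psi$ on $X$ with $\omega_\psi\ge0$ and $\max\psi=0$ satisfies*

$$\int_Xe^{-\alpha\psi}\,\omega^n\le\kappa^C.$$

By Assumption 2.1 (ii) there is a unique *Ricci potential* $F$ with

$$dd^cF=\operatorname{Ric}\omega+m\omega,\qquad \min F=0.$$

**Lemma 2.8.** *We have $\max F\le C\log(d\kappa)$ and $F\in\mathcal G(K,K)$.*

*Proof.* In the general type case, adjunction gives $F=-\log\det(Df\,Df^*)+\text{const}$ on $|z|=1$. The determinant lies between $1/K$ and $K$, which gives the bound.

Otherwise, let $g$ be the genus of a smooth linear curve section of $X$. Then $mD=2g-2-(n-1)D\le D^2$, so $m\le C$. The Gauss equation gives $\operatorname{Ric}\omega\le(n+1)\omega$. Thus Theorem 2.7 applies to $-F/(m+n+1)$ and gives $\int e^{\alpha'F}\omega^n\le K$ with $\alpha'\ge1/C$. Also $dd^cF\ge-K\omega$. The submean inequality on a ball of radius $1/K$, followed by Jensen's inequality, gives $e^{\alpha'(F(x)-1)}\le K$ for every $x$.

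In both cases write $\omega=dd^cw_0$ in a standard chart, with $w_0=\log(1+|w|^2+|\Gamma|^2)$. Then $F+\log\det(\partial_j\partial_{\bar k}w_0)-mw_0$ is pluriharmonic and bounded by $K$. The derivative bounds follow. ∎

## 3. The regularized continuity method

Fix $B$ with $1\le B\le K$ and $\operatorname{Ric}\omega\ge-B\omega$. For $0\le t\le1$ put

$$\beta_t=m+(1-t)B,\qquad \mathcal F_t(\varphi)=\log\frac{\omega_\varphi^n}{\omega^n}-\beta_t\varphi-tF.$$

By [1, 24] there is a unique smooth $\varphi_t$ with $\omega_t:=\omega_{\varphi_t}>0$, $\max\varphi_t=0$ and

$$\mathcal F_t(\varphi_t)=\text{const}.\tag{3.1}$$

Applying $dd^c$ gives

$$\operatorname{Ric}\omega_t=-\beta_t\omega_t+(1-t)\big(\operatorname{Ric}\omega+(m+B)\omega\big)\ \ge\ -\beta_t\omega_t.\tag{3.2}$$

In particular $\varphi_0=0$ and $\omega_1=\omega_{KE}$.

Given a finite set $Z\subset X$ and a function $v$ with $\omega_v>0$, let $\mathcal N_t(v)$ be a minimizer of

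$$\operatorname{osc}_Z\big(\mathcal F_t(v)+\mathcal F_t'(v)(u-v)\big),\qquad u\in\mathcal V_k.\tag{3.3}$$

This is a linear program in the coefficients of $u$.

> **Algorithm 1.**
>
> **input:** $f$, $m$, an upper bound for $\kappa$, and $\varepsilon$.
>
> **init:** choose $B,J,k,Z,P$ as in Assumption 4.1, approximate $F$, and set $v=0$.
>
> 1. For $j=1,\dots,P$, set $v\leftarrow\mathcal N_{j/P}(v)$.
> 2. Repeat $J$ times: $v\leftarrow\mathcal N_1(v)$.
>
> **output:** $\omega_v$.

We must show that the path is polynomially well conditioned, that each step contracts the error, and that polynomially many steps suffice.

### 3.1. A priori estimates

**Theorem 3.1.** *Let Assumption 2.1 hold. Then for all $t\in[0,1]$, and in particular for the Kähler–Einstein metric,*

(i) $\operatorname{osc}\varphi_t\le C\log(d\kappa)$,

(ii) $K^{-1}\omega\le\omega_t\le K\omega$,

(iii) $\varphi_t\in\mathcal G(K,K)$.

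*Proof.* Write $G=\log(\omega_t^n/\omega^n)=\beta_t\varphi_t+tF+c$. We have $G\le0$ at a maximum of $\varphi_t$ and $G\ge0$ at a minimum. Hence $-\max F\le\beta_t\varphi_t+c\le0$ everywhere, and so

$$|G|\le\max F,\qquad \beta_t\operatorname{osc}\varphi_t\le\max F.\tag{3.4}$$

In the general type case $\beta_t\ge1$, and (i) follows from Lemma 2.8.

Otherwise consider the probability measure $\mu=\omega_t^n/\int\omega^n$. By (3.4) and Lemma 2.8 we have $\mu\le K\omega^n$. Thus $\int e^{-\alpha\psi}d\mu\le K$ for all $\psi$ as in Theorem 2.7. We may assume $\log K\ge1$, and Jensen's inequality gives

$$\int e^{-\alpha\psi/\log K}\,d\mu\le e.$$

Consequently $\|\psi\|_{L^{2n+2}(\mu)}\le C\log K$. Lemma 6.1 below now yields (i).

For (ii), let $\Delta_t=\operatorname{tr}_{\omega_t}dd^c$ and $u=\operatorname{tr}_{\omega_t}\omega$. We apply the Chern–Lu inequality [19] to the inclusion $(X,\omega_t)\to(\mathbb P^N,\omega)$. The source satisfies (3.2) and the target has bisectional curvature at most $2$, so

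$$\Delta_t\log u\ge-\beta_t-2u.$$

Since $\Delta_t\varphi_t=n-u$, this gives

$$\Delta_t(\log u-3\varphi_t)\ge u-\beta_t-3n.$$

The maximum principle and (i) give $u\le(\beta_t+3n)e^{3\operatorname{osc}\varphi_t}\le K$. Hence $\omega_t\ge\omega/K$, and the bound on $G$ then gives $\omega_t\le K\omega$.

Part (iii) is proved in Section 6.4. ∎

**Remark 3.2.** The curvature of $(X,\omega)$ may be as large as a power of $\kappa$. In the proof of (ii) it enters only through the factor $\beta_t+3n$, and the exponent $3$ is universal. This is why a logarithmic bound on the potential gives a polynomial bound on the metric.

### 3.2. Convergence of the Newton step

The linearization of $\mathcal F_t$ at $\varphi_t$ is $\mathcal L_t=\Delta_t-\beta_t$.

**Lemma 3.3.** *For smooth $u$ we have $[u]_2\le K[\mathcal L_tu]_2$.*

*Proof.* We may assume $\int u\,\omega_t^n=0$. By Theorem 3.1 (ii), the Poincaré inequality holds for $\omega_t$ with constant $K$. Hence for every constant $c$,

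$$\int u\,(c-\mathcal L_tu)\,\omega_t^n=\int\big(|\partial u|_{\omega_t}^2+\beta_tu^2\big)\,\omega_t^n\ge\frac1K\int u^2\,\omega_t^n.$$

Now apply the Cauchy–Schwarz inequality and Theorem 3.1 (ii) again. ∎

Given $J$, fix $k\le(KJ)^C$ as in Lemma 2.6, valid for $F$ and all $\varphi_t$. Then fix $b$ with $\max(J,K)\le b\le(KJ)^C$ such that

$$u-\varphi_t,\quad \mathcal L_t(u-\varphi_t),\quad u-F,\quad \Delta_0(u-F)$$

belong to $\mathcal G(2^b,b)$ for all $u\in\mathcal V_k$ and all $t$. This is possible by Theorem 3.1 and Lemmas 2.6 and 2.8. Let $Z$ be as in Lemma 2.5.

**Proposition 3.4.** *There is $\Theta\le(KJ)^C$ with the following property. If $2^{-J/2}\le\eta\le1/\Theta$ and $[v-\varphi_t]\le\eta$, then $\omega_v>0$ and*

$$[\mathcal N_t(v)-\varphi_t]\le\eta/2.$$

*This remains true if the objective (3.3) is evaluated and minimized with errors of at most $2^{-J}$.*

*Proof.* For $\eta\le1/K$, Theorem 3.1 (ii) gives $\omega_v\ge\omega/K$. The second derivatives of $\log\det$ are then bounded by $K$ on the segment between $\omega_t$ and $\omega_v$. By Taylor's formula and (3.1), pointwise on $X$,

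$$\mathcal F_t(v)+\mathcal F_t'(v)(u-v)=\text{const}+\mathcal L_t(u-\varphi_t)+O\big(K\eta^2+K\eta\,[u-\varphi_t]\big).$$

Insert the approximation $u_*$ of $\varphi_t$ from Lemma 2.6. Since $2^{-J}\le\eta^2$, the minimum of (3.3) is at most $K\eta^2$. So $u=\mathcal N_t(v)$ satisfies

$$\operatorname{osc}_Z\mathcal L_t(u-\varphi_t)\le K\big(\eta^2+\eta\,[u-\varphi_t]\big).$$

Apply the second inequality of Lemma 2.5, then Lemma 3.3, then the first inequality of Lemma 2.5. As $2^{-b}\le\eta^2$, we obtain

$$[u-\varphi_t]\le b^C\big(\eta^2+\eta\,[u-\varphi_t]\big).$$

The claim follows with $\Theta=4b^C$. Errors of size $2^{-J}$ are absorbed by the term $K\eta^2$. ∎

### 3.3. Updating the parameter

**Proposition 3.5.** *For $t,t'\in[0,1]$ we have $[\varphi_t-\varphi_{t'}]\le b^C\big(|t-t'|+2^{-b}\big)$.*

*Proof.* The operator $\mathcal L_t$ is invertible modulo constants. By the implicit function theorem, $\varphi_t$ therefore depends smoothly on $t$ modulo constants. Differentiating (3.1) gives

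$$\mathcal L_t\dot\varphi_t=F-B\varphi_t+\text{const}.$$

Lemma 3.3 yields $[\dot\varphi_t]_2\le K$. Integrate in $t$ and apply Lemma 2.5. ∎

## 4. The global strategy

We collect the conditions on the parameters of Algorithm 1.

**Assumption 4.1.**

(i) $B=\lceil(d\kappa)^C\rceil$, with $C$ so large that $\operatorname{Ric}\omega\ge-B\omega$.

(ii) $J=\lceil C\log(K/\varepsilon)\rceil$, with $C$ so large that $2^{-J/2}\le1/\Theta$ and $K2^{-J/2}\le\varepsilon$.

(iii) $k$, $b$ and $Z$ are chosen as in Section 3.2, with $|Z|\le b^C$.

(iv) $P=b^C$, with $C$ so large that $[\varphi_{j/P}-\varphi_{(j-1)/P}]\le1/(2\Theta)$ for all $j$.

These choices are possible because $\Theta\le(KJ)^C$, and because $\Theta b^C2^{-b}$ is small for large $b$.

**Theorem 4.2.** *Fix $N$ and $d$. Let $f$ have coefficients in $\mathbb Q(i)$ and total bit length $L$, let Assumption 2.1 hold, and let $0<\varepsilon<1/2$. Then Algorithm 1 returns an explicit function $v=p(z,\bar z)/|z|^{2k}$ with*

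$$(1-\varepsilon)\,\omega_{KE}\le\omega+dd^cv\le(1+\varepsilon)\,\omega_{KE}\quad\text{on }X.$$

*It is deterministic and uses at most $\big(d\kappa+L+\log(1/\varepsilon)\big)^C$ bit operations. In the general type case, $d$ may be part of the input and $C$ depends only on $N$.*

*Proof.* *Sample points.* Divide the unit sphere of $\mathbb C^{N+1}$ by a grid of mesh $b^{-C}$. For each cell, decide whether it contains a zero of $f$, and if so compute one. For a fixed number of variables this takes time polynomial in the degree and the bit length [2]. By Lemma 2.3 the resulting set $Z$ is dense enough for the intrinsic metric.

At each point of $Z$ we need the tangent space and the second fundamental form of $X$. They are obtained from $Df$ and $D^2f$ by linear algebra with condition number at most $K$. So they can be approximated to polynomially many bits in polynomial time.

*The Ricci potential.* We have $\Delta_0F=\operatorname{tr}_\omega\operatorname{Ric}\omega+nm$. Minimize

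$$\operatorname{osc}_Z\big(\Delta_0u-\operatorname{tr}_\omega\operatorname{Ric}\omega\big),\qquad u\in\mathcal V_k,$$

with the parameters that belong to $2J$ in place of $J$. By Lemma 2.6 the minimum is at most $K2^{-2J}$. By Lemma 2.5 and the Poincaré inequality, the minimizer $\tilde F$ satisfies

$$[\tilde F-F]\le(KJ)^C2^{-2J}\le2^{-J-3}.$$

We use $\tilde F$ in (3.3), as Proposition 3.4 permits.

*The iteration.* Initially $v=\varphi_0=0$. Suppose that $[v-\varphi_{(j-1)/P}]\le1/(2\Theta)$. By Assumption 4.1 (iv) we have $[v-\varphi_{j/P}]\le1/\Theta$, and Proposition 3.4 restores the bound $1/(2\Theta)$ at the parameter $j/P$. By induction this bound holds at $t=1$.

Each further step halves the error bound until it falls below $2^{-J/2}$, and it then stays below that value. Theorem 3.1 (ii) and Assumption 4.1 (ii) give the asserted accuracy.

*The cost.* We solve $P+J+1$ linear programs. Each has polynomially many variables and constraints, and its variables are bounded by $2^{k^2}$. Rounding the data and the solution to polynomially many bits therefore changes the objective by less than the tolerance of Proposition 3.4. Each program is solved in polynomial time [15]. ∎

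## 5. Examples

### 5.1. Degenerations and heights

Let $f_\tau$ depend polynomially on a parameter $\tau$ in a compact semialgebraic set of any dimension. Suppose that Assumption 2.1 holds, with fixed $n$, outside a closed semialgebraic subset $\Sigma$. There $\kappa$ is continuous and semialgebraic, so $\kappa\le C_1\operatorname{dist}(\tau,\Sigma)^{-C_1}$ by the Łojasiewicz inequality [4].

By Theorem 3.1, the Kähler–Einstein potentials grow at most logarithmically in $1/\operatorname{dist}(\tau,\Sigma)$. Their curvature grows at most polynomially. The varieties over $\Sigma$ may be arbitrarily singular, reducible or non-reduced.

Similarly, if $f$ has integer coefficients with at most $h$ bits, then $\kappa\le2^{Ch}$ by quantifier elimination [2]. Hence $\operatorname{osc}\varphi_1\le Ch$.

### 5.2. The rates cannot be improved in kind

Consider the plane cubics $z_0z_1z_2+\tau(z_0^3+z_1^3+z_2^3)=0$ as $\tau\to0^+$. Here $\kappa\asymp\tau^{-1/2}$. Put $\lambda=\log(1/\tau)$.

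Near $[1:0:0]$ the curve contains a neck on which $xy\approx-\tau$. The holomorphic differential is comparable to $dx/x$ there, and its squared $L^2$ norm on the whole curve is of order $\lambda$. So on the neck

$$\omega_{KE}\asymp\lambda^{-1}\,\frac{i\,dx\wedge d\bar x}{|x|^2}.$$

At $|x|=\tau^{1/2}$ this gives $\omega_{KE}/\omega\asymp\kappa^2/\log\kappa$.

On $\tau^{1/3}<|x|<\tau^{1/6}$ the form $\omega$ has a bounded potential $w_0$. The circular means of $\varphi_1+w_0$, as functions of $\log|x|$, have second derivative of order $1/\lambda$ on an interval of length $\lambda/6$. Hence $\operatorname{osc}\varphi_1\ge c\log\kappa$.

### 5.3. Random hypersurfaces

Let $f$ be a random polynomial of degree $d\ge N+2$ with the unitarily invariant complex Gaussian distribution, normalized by $\mathbb E|f(z)|^2=|z|^{2d}$. Let $0<\eta<1$. With probability at least $1-\eta/2$ we have $\|f\|\le M:=d^C/\eta$.

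In that event, if $|\nabla f|\le\sigma$ at some unit vector, then $|\nabla f|\le2\sigma$ on a ball in $\mathbb P^N$ of radius $\sigma/(Cd^2M)$. On the other hand, the expected volume of $\{|\nabla f|\le2\sigma\}$ is at most $C\sigma^{2N+2}$. Markov's inequality gives $\kappa\le(d/\eta)^C$ with probability at least $1-\eta$, where $C=C(N)$.

The bound survives rounding the coefficients to polynomially many bits. So with probability at least $1-\eta$, the Kähler–Einstein metric of the rounded hypersurface is computed in time $\big(d/\eta+\log(1/\varepsilon)\big)^C$.

## 6. Proofs of selected results

### 6.1. Proofs of Lemmas 2.5 and 2.6

*Proof of Lemma 2.5.* Subtract from $u$ its mean for the first inequality, and its value at a point of $Z$ for the second. In a standard chart take a cube of side $\rho=b^{-C_1}$ around the centre. For $C_1$ large, the Taylor polynomial $q$ of $u$ of degree $\lceil3b\rceil$ differs from $u$ by at most $2^{-b}$ in $C^2$ on this cube.

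Markov's inequality gives $\|\nabla q\|_\infty\le Cb^2\rho^{-1}\|q\|_\infty$. It follows that $\|q\|_{C^2}\le b^C\|q\|_\infty$, and that $|q|\ge\|q\|_\infty/2$ on a subcube of side $b^{-C}$. This subcube has volume at least $b^{-C}$ and contains a point of $Z$. Both inequalities follow. ∎

*Proof of Lemma 2.6.* The map $z\mapsto zz^*/|z|^2$ embeds $\mathbb P^N$ in a cube $[-1,1]^q$ of Hermitian matrices. By Lemma 2.3, the image of $X$ is a coordinate plane in real analytic coordinates on balls of radius $1/K$, with polynomial bounds. Extend $u$ constantly in the normal directions and glue with a Gevrey partition of unity. This gives an extension $\tilde u$ to $\mathbb R^q$ whose $j$-th derivatives are at most $K^{j+1}(j!)^s$.

The Fourier coefficients of $\tilde u(2\cos\vartheta_1,\dots,2\cos\vartheta_q)$ at frequency $\nu$ are then at most $K\exp\big(-(|\nu|/K)^{1/s}\big)$. So truncating the Chebyshev series at total degree $k\ge(KJ)^C$ leaves an error of at most $2^{-J}$ in $C^2(X)$. Homogenize the truncation using $\operatorname{tr}(zz^*/|z|^2)=1$. The resulting coefficients are at most $KC^k\le2^{k^2}$.

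The last assertion follows from Cauchy's estimates, with $z$ and $\bar z$ treated as independent variables. ∎

### 6.2. Proof of Theorem 2.7

Projection to $\mathbb P^n$ was used in [6] to bound the integral in terms of the mean of $\psi$. To replace the mean by the maximum, we must compare the values of $\psi$ on different sheets of the projection. We do so on a single curve.

**Step 1: a well-conditioned projection.** For unitary coordinates $z_0,\dots,z_N$, let $\Pi=[z_0:\dots:z_n]$. Let $\ell\subset\mathbb P^n$ be the line $z_2=\dots=z_n=0$, with $\ell=\mathbb P^1$ if $n=1$, and let $\omega'$ be the Fubini–Study form of $\mathbb P^n$. For $0<\delta\le1/2$, call the coordinates *$\delta$-good for $(X,x,y)$*, where $x,y\in X$, if the following hold.

(a) $|z_0|^2+\dots+|z_n|^2\ge\delta^2|z|^2$ on $X$.

(b) $Y=X\cap\Pi^{-1}(\ell)$ is a transverse intersection that contains $x$.

(c) Each singular fibre of $\Pi|_Y$ has exactly $D-1$ points. The critical values and $\Pi(x)$ have mutual chordal distances at least $\delta$.

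(d) $\Pi^*\omega'^n\ge\delta\,\omega^n$ at $y$.

Being an intersection of ample divisors in a connected manifold, the curve $Y$ is connected.

Every triple admits good coordinates for some $\delta>0$. Take $z_2,\dots,z_n$ general among the linear forms vanishing at $x$. Bertini's theorem, and transversality at $x$ itself, give (b). Take $z_0,z_1$ general. They define a base point free Lefschetz pencil on $Y$ whose member through $x$ is smooth, which gives (a) and (c). These $n+1$ forms are independent on the cone over the tangent space at $y$, which gives (d). Finally, orthonormalize the forms, beginning with $z_2,\dots,z_n$, and complete them to a unitary basis.

Let $\delta(f,x,y)$ be the supremum of the admissible $\delta$, and put

$$g(\tau)=\inf\{\delta(f,x,y):\ \kappa(f)\le\tau\}.$$

The infimum is over all $f$ satisfying Assumption 2.1 (i), with $N$ and $d$ fixed, and is taken to be $1/2$ if there are none.

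We claim that $g(\tau)>0$. Consider a sequence of triples with $\kappa\le\tau$. By Lemma 2.3 and Montel's theorem, a subsequence of the varieties converges, locally as holomorphic graphs, to a compact connected complex submanifold. The limit is algebraic by Chow's theorem. We may assume that the marked points converge too. After unitary maps tending to the identity, we may also assume that the point $x$ is constant.

Take $\delta$-good coordinates for the limit. Transversality, simple critical points and distinct critical values persist under this convergence. So the same coordinates are $\delta/2$-good for all late terms of the subsequence, which proves the claim.

There are finitely many choices of $n$, $r$ and the degrees. Conditions (a)–(d) are first order formulas over $\mathbb R$, and connectedness of $X$ is a semialgebraic condition on $f$ by Hardt's triviality theorem [4]. So $g$ is a positive, non-increasing semialgebraic function. Such a function is bounded below by a power, so $g(\tau)\ge\tau^{-C}$ for $\tau\ge2$. Hence good coordinates always exist with $\delta=\kappa^{-C}$.

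**Step 2: comparison of the sheets.** Let $x$ be a maximum point of $\psi$ and let $y\in X$ be arbitrary. Take $\delta$-good coordinates with $\delta=\kappa^{-C}$, and put

$$u=\psi+\log\frac{\delta^2|z|^2}{|z_0|^2+\dots+|z_n|^2}.$$

Then

$$u\le\psi\le0,\qquad u(x)\ge2\log\delta,\qquad dd^cu\ge-\Pi^*\omega'.$$

For $T>0$ let $v=\max(u,-T)$ on $Y$. Integration by parts gives

$$\int_Yi\,\partial v\wedge\bar\partial v=-\int_Y(v+T)\,dd^cu\le T\int_Y\Pi^*\omega'=2\pi DT.\tag{6.1}$$

The set $\Sigma\subset\ell$ of critical values has at most $D^2$ points. Let $\Omega$ be the complement of its $\delta/4$-neighbourhood. The removed discs are disjoint and each contains one critical value, so $\Pi^{-1}(\Omega)\cap Y$ is connected.

Choose a Whitney family of discs $U_i\subset\ell$, with centres $c_i\in\Omega$ and radii $\frac1{100}\min\{1,\operatorname{dist}(c_i,\Sigma)\}$. We require that they have bounded overlap, that their concentric halves cover $\Omega$, and that $c_0=\Pi(x)$. At most $C\log(1/\delta)$ discs are needed, and each has $D$ unramified lifts to $Y$.

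Call two lifts adjacent if their halves meet. The adjacency graph is connected. Adjacent lifts have comparable radii and overlap in a fixed proportion of their area. By the Poincaré inequality, which is scale invariant in real dimension two, the means of $v$ on adjacent lifts differ by at most $C$ times the Dirichlet norm of $v$ on their union. Sum along a simple path, and use the Cauchy–Schwarz inequality and (6.1). This shows that the means of $v$ on any two lifts differ by at most

$$C\sqrt{T\log(1/\delta)}.$$

On the lift of $U_0$ centred at $x$, the submean inequality shows that the mean of $v$ is at least $2\log\delta-C$. Choose $T=C_2\log(1/\delta)$ with $C_2$ large. Then the mean of $v$ on every lift is at least $-T/(2D)$.

Since $v\le0$, the set $\{u\le-T\}$ occupies at most a fraction $1/(2D)$ of each lift of $U_0$. Hence there is a point of $U_0$ at all of whose $D$ preimages $u>-T$.

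**Step 3: conclusion.** Let $H$ be the function on $\mathbb P^n$ obtained by summing $u$ over the fibres of $\Pi|_X$, with multiplicity. It is continuous and $D\omega'+dd^cH\ge0$. Step 2 gives $\max H\ge-DT$, and $u\le0$ gives $\psi\ge u\ge H\circ\Pi$.

By the Hörmander–Tian estimate [22] there is $\alpha_0=\alpha_0(n)>0$ such that

$$\int_{\mathbb P^n}e^{-\alpha_0(\chi-\sup\chi)}\,\omega'^n\le C$$

for all $\omega'$-plurisubharmonic $\chi$. Apply this to $H/D$, with $\alpha=\alpha_0/d^N\le\alpha_0/D$. We obtain

$$\int_Xe^{-\alpha\psi}\,\Pi^*\omega'^n\le D\int_{\mathbb P^n}e^{-\alpha H}\,\omega'^n\le Ce^{\alpha_0T}\le\kappa^C.$$

By (a) and Lemma 2.3, the ratio $\Pi^*\omega'^n/\omega^n$ is $K$-Lipschitz. By (d) it is therefore at least $\delta/2$ on a ball of radius $1/K$ about $y$. So the integral of $e^{-\alpha\psi}\omega^n$ over this ball is at most $K$. Since $y$ was arbitrary and $K$ such balls cover $X$, the theorem follows. ∎

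### 6.3. The estimate of the potential

The following is a scale-invariant form of Kołodziej's estimate [16]. The proof is the argument of Guo, Phong and Tong [10], which we include because the linear dependence on $\Lambda$ is essential.

**Lemma 6.1.** *Let $\varphi$ be smooth with $\omega_\varphi>0$, and let $\mu=\omega_\varphi^n/\int\omega^n$. Suppose that $\|\psi\|_{L^{2n+2}(\mu)}\le\Lambda$ for all smooth $\psi$ with $\omega_\psi\ge0$ and $\max\psi=0$. Then $\operatorname{osc}\varphi\le C(n)\Lambda$.*

*Proof.* After dividing $\omega$ and all potentials by $\Lambda$, we may assume $\Lambda=1$. Normalize $\max\varphi=0$. For $a\ge0$ put

$$E(a)=\mu\{\varphi<-a\},\qquad A_a=\int(-\varphi-a)_+\,d\mu\le1.$$

Let $\theta$ be a smooth positive function with $\theta\ge(-\varphi-a)_+$ and $A:=\int\theta\,d\mu\le2$. By Yau's theorem there is $\psi$ with $\omega_\psi^n=A^{-1}\theta\,\omega_\varphi^n$ and $\max\psi=0$.

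Put $\gamma=n/(n+1)$ and $e_0=(A\gamma^{-n})^{1/(n+1)}$. We claim that

$$-\varphi-a\le e_0(\gamma A-\psi)^\gamma.\tag{6.2}$$

Consider a point where the left side minus the right side is maximal. There $dd^c\varphi\ge\xi\,dd^c\psi$, where $\xi=e_0\gamma(\gamma A-\psi)^{\gamma-1}\le1$. Hence $\omega_\varphi\ge\xi\omega_\psi$, and taking determinants gives

$$\theta\le A\xi^{-n}=e_0(\gamma A-\psi)^\gamma$$

at that point. This proves (6.2).

Integrate (6.2) over $\{\varphi<-a\}$, apply Hölder's inequality, and let $A\to A_a$. We obtain

$$A_a\le CA_a^{1/(n+1)}E(a)^{1-1/(2n+2)}.$$

Therefore $a'E(a+a')\le A_a\le CE(a)^{1+1/(2n)}$ for all $a'>0$. Increasing $a$ by $2CE(a)^{1/(2n)}$ thus halves $E$. Starting from $a=0$, these increments have a bounded sum. So $E(a)=0$ for some $a\le C(n)$. ∎

### 6.4. Proof of Theorem 3.1 (iii)

*Third derivatives.* Let $\Psi=\nabla-\hat\nabla$ be the difference of the connections of $\omega_t$ and $\omega$, and let $S=|\Psi|^2_{\omega_t}$. Write $\widehat{Rm}$ for the curvature of $\omega$, and $*$ for contractions with the two metrics. Calabi's identities, in the form of [20], give

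$$\Delta_tS\ge\operatorname{Ric}\omega_t*\Psi*\bar\Psi+\big(\nabla\operatorname{Ric}\omega_t+\nabla\widehat{Rm}\big)*\Psi,$$

$$\Delta_t\operatorname{tr}_\omega\omega_t\ge K^{-1}S-\operatorname{tr}_\omega\operatorname{Ric}\omega_t-K|\widehat{Rm}|.$$

Here we have used part (ii). By (3.2), $\operatorname{Ric}\omega_t+\beta_t\omega_t$ is a tensor that is bounded by $K$ together with its $\hat\nabla$-derivative. The same holds for $\widehat{Rm}$. Since $\nabla=\hat\nabla+\Psi$, we obtain

$$\Delta_tS\ge-K(S+1),\qquad \Delta_t\operatorname{tr}_\omega\omega_t\ge S/K-K.$$

The maximum principle, applied to $S+2K^2\operatorname{tr}_\omega\omega_t$, shows that $S$ is polynomially bounded. So the coefficients of $\omega_t$ are $K$-Lipschitz in standard charts. By the Schauder estimate for the Euclidean Laplacian, $\|\varphi_t\|_{C^{2,1/2}}\le K$.

*Higher derivatives.* Rescale the ball $|w|\le\varrho/2$ to the unit ball. The local potential $W=\varphi_t+w_0$ solves

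$$\det(W_{j\bar k})=e^{\beta_tW+h},$$

where $h\in\mathcal G(K,K)$ by Lemma 2.8. Let $\mathcal M=\operatorname{cof}(W)^{j\bar k}\partial_j\partial_{\bar k}$, and let $\mathcal B_l$ be the ball of radius $\frac12+\frac1{l+3}$.

The ellipticity and Lipschitz constants of $\mathcal M$ are at most $K$. Freezing its coefficients on balls of radius $1/(K(l+1)^2)$ gives the interior Schauder estimate

$$\|u\|_{C^{2,1/2}(\mathcal B_{l+1})}\le K(l+1)^6\big(\|\mathcal Mu\|_{C^{1/2}(\mathcal B_l)}+\|u\|_{C^0(\mathcal B_l)}\big).\tag{6.3}$$

Put $a_l=\max_{|\nu|=l}\|\partial^\nu W\|_{C^{2,1/2}(\mathcal B_l)}$. Differentiating the equation once and using (6.3) gives $a_0,a_1\le K$. We prove by induction that

$$a_l\le A\,R^{\max(l-1,0)}(l!)^s,$$

with $A$ and $R$ polynomially bounded. Choose them so large that this holds for $l\le1$, and holds for all $l$ with $h$ in place of $W$.

Let $l\ge1$ and $|\nu|=l+1$. By the Leibniz rule, $\partial^\nu\det(W_{j\bar k})-\mathcal M\partial^\nu W$ is a sum of products in which at least two factors are differentiated. The corresponding multinomial coefficients are at least $l+1$. So the $C^{1/2}$ norm of this sum is at most

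$$CA^nR^{l-1}((l+1)!)^s(l+1)^{n+1-s}.$$

On the other hand, the equation gives $\partial\det=\det\cdot\,\partial(\beta_tW+h)$. Applying $l$ further derivatives to this product of $n+1$ factors yields

$$\|\partial^\nu\det(W_{j\bar k})\|_{C^{1/2}}\le KA^{n+1}R^{l-1}(l!)^s(l+1)^n.$$

Insert both bounds in (6.3). Since $s=n+7$, we obtain

$$a_{l+1}\le KA^{n+1}R^{l-1}((l+1)!)^s.$$

The induction closes if $R\ge KA^n$. The chart was centred at an arbitrary point of $X$, so $\varphi_t\in\mathcal G(K,K)$. ∎

## 7. Conclusions

We have shown that Kähler–Einstein metrics of non-positive Ricci curvature on projective varieties are polynomially conditioned, with logarithmic potentials. One algorithm computes all of them in time polynomial in the condition number and the number of digits.

The result has three limitations. The exponent in Theorem 2.7 comes from semialgebraic geometry, and we have not computed it, so the algorithm is a complexity result and has not been implemented. The running time is polynomial in $\kappa$, and we do not know whether a local representation of the metric could make it polynomial in $\log\kappa$. Finally, the Fano case is not treated.

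## List of constants

| Symbol | Meaning or value | Reference |
|---|---|---|
| $\kappa$ | condition number | Definition 2.2 |
| $K$ | any quantity at most $(d\kappa)^C$ | Section 2 |
| $D$ | $\deg X\le d^N$ | Section 2 |
| $\varrho$ | chart radius, at least $1/K$ | Lemma 2.3 |
| $s$ | $n+7$ | Definition 2.4 |
| $\alpha$ | integrability exponent | Theorem 2.7 |
| $B$, $\beta_t$ | $\operatorname{Ric}\omega\ge-B\omega$, $\ \beta_t=m+(1-t)B$ | Section 3 |
| $k$, $b$ | degree and Gevrey parameter, at most $(KJ)^C$ | Section 3.2 |
| $1/\Theta$ | radius of the region of convergence | Proposition 3.4 |
| $J$, $P$ | accuracy parameter and number of continuation steps | Assumption 4.1 |

## References

[1] T. Aubin, Équations du type Monge–Ampère sur les variétés kählériennes compactes, *Bull. Sci. Math.* 102 (1978).

[2] S. Basu, R. Pollack, M.-F. Roy, *Algorithms in Real Algebraic Geometry*, 2nd ed., Springer, 2006.

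[3] R. Berman, S. Boucksom, V. Guedj, A. Zeriahi, A variational approach to complex Monge–Ampère equations, *Publ. Math. IHÉS* 117 (2013).

[4] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

[5] P. Bürgisser, F. Cucker, *Condition*, Springer, 2013.

[6] E. Di Nezza, V. Guedj, H. Guenancia, Families of singular Kähler–Einstein metrics, *J. Eur. Math. Soc.* 25 (2023).

[7] S. K. Donaldson, Some numerical results in complex differential geometry, *Pure Appl. Math. Q.* 5 (2009).

[8] M. R. Douglas, J. Gómez-Serrano, F. Lehmann, D. Platt, Y. Qi, A constructive computer-assisted existence proof for a Calabi–Yau metric, arXiv:2611.16908.

[9] M. R. Douglas, R. L. Karp, S. Lukic, R. Reinbacher, Numerical Calabi–Yau metrics, *J. Math. Phys.* 49 (2008).

[10] B. Guo, D. H. Phong, F. Tong, On $L^\infty$ estimates for complex Monge–Ampère equations, *Ann. of Math.* 198 (2023).

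[11] M. Headrick, A. Nassar, Energy functionals for Calabi–Yau metrics, arXiv:0908.2635.

[12] M. Headrick, T. Wiseman, Numerical Ricci-flat metrics on K3, *Class. Quantum Grav.* 22 (2005).

[13] T. Jeffres, R. Mazzeo, Y. A. Rubinstein, Kähler–Einstein metrics with edge singularities, *Ann. of Math.* 183 (2016).

[14] J. Keller, Ricci iterations on Kähler classes, *J. Inst. Math. Jussieu* 8 (2009).

[15] L. G. Khachiyan, A polynomial algorithm in linear programming, *Soviet Math. Dokl.* 20 (1979).

[16] S. Kołodziej, The complex Monge–Ampère equation, *Acta Math.* 180 (1998).

[17] M. Larfors, A. Lukas, F. Ruehle, R. Schneider, Numerical metrics for complete intersection and Kreuzer–Skarke Calabi–Yau manifolds, arXiv:2205.13408.

[18] Y. Li, Uniform Skoda integrability and Calabi–Yau degeneration, *Anal. PDE* 17 (2024).

[19] Y.-C. Lu, Holomorphic mappings of complex manifolds, *J. Differential Geom.* 2 (1968).

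[20] D. H. Phong, N. Šešum, J. Sturm, Multiplier ideal sheaves and the Kähler–Ricci flow, *Comm. Anal. Geom.* 15 (2007).

[21] R. Ramlau, TIGRA, an iterative algorithm for regularizing nonlinear ill-posed problems, *Inverse Problems* 19 (2003).

[22] G. Tian, On Kähler–Einstein metrics on certain Kähler manifolds with $C_1(M)>0$, *Invent. Math.* 89 (1987).

[23] W. Wang, S. W. Anzengruber, R. Ramlau, B. Han, A global minimization algorithm for Tikhonov functionals with sparsity constraints, arXiv preprint, 2014.

[24] S.-T. Yau, On the Ricci curvature of a compact Kähler manifold and the complex Monge–Ampère equation I, *Comm. Pure Appl. Math.* 31 (1978).
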